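# The iteration number of the Weisfeiler–Leman algorithm on graphs is Θ(n^{k−1})

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k\ge2$ we construct $n$-vertex graphs on which the $k$-dimensional Weisfeiler–Leman algorithm needs $\Omega(n^{k-1})$ rounds to stabilise. This improves the bound $\Omega(n^{k/2})$ of Grohe, Lichter, Neuen and Schweitzer and matches the upper bound of Döring and Neuen. More generally, for $1\le c\le k-1$ we give graphs that are distinguished in dimension $k$ but need $\Omega(n^{k-c})$ rounds even in dimension $k+c-1$. We show that this is optimal whenever $c\le k/2$. The construction resembles the chain method of Fabian, Morris and Szabó from graph bootstrap percolation.

## 1. Introduction

The $k$-dimensional Weisfeiler–Leman algorithm ($k$-WL) repeatedly refines a colouring of the $k$-tuples of vertices of a graph. Let $\mathrm{WL}_k(n)$ be the maximum number of rounds it needs to stabilise on an $n$-vertex graph. This quantity also governs the quantifier rank needed in $(k+1)$-variable counting logic. Throughout, $k\ge2$ is fixed and implied constants may depend on $k$.

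### Previous results

Trivially $\mathrm{WL}_k(n)<n^k$. After work on $k=2$ by Kiefer and Schweitzer [12] and by Lichter, Ponomarenko and Schweitzer [13], Grohe, Lichter and Neuen [9] proved $\mathrm{WL}_k(n)=O(n^{k-1}\log n)$. Döring and Neuen [6] recently removed the logarithm.

Fürer [8] proved $\mathrm{WL}_k(n)=\Omega(n)$. For relational structures of arity $k$, lower bounds $n^{\Omega(k/\log k)}$ and $n^{\Omega(k)}$ were obtained in [3] and [9]. The best lower bound is due to Grohe, Lichter, Neuen and Schweitzer [10]. The state of the art was therefore
$$\Omega(n^{k/2})\le \mathrm{WL}_k(n)\le O(n^{k-1}),$$
with the exponent unknown for every $k\ge3$.

One can also ask how many rounds a higher dimension saves. For $1\le c\le k-1$, de Rezende, Fleming, Janett, Nordström and Pang [5] found graphs distinguished by $k$-WL for which $(k+c-1)$-WL needs $\Omega(n^{k/(c+1)})$ rounds. In the other direction, dimension about $3k/2$ always brings the number of rounds down to $O(n^{\lfloor k/2\rfloor+1}\log n)$ [9].

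### New results

**Theorem 1.** Let $k\ge2$ and $1\le c\le k-1$. For every sufficiently large $n$ there are two simple uncoloured $n$-vertex graphs that are distinguished by $k$-WL, but that $(k+c-1)$-WL needs $\Omega(n^{k-c})$ rounds to distinguish.

The case $c=1$, together with the upper bound of [6], determines the iteration number.

**Corollary 2.** $\mathrm{WL}_k(n)=\Theta(n^{k-1})$ for every fixed $k\ge2$.

The exponent $k-c$ exceeds the exponent $k/(c+1)$ of [5] for all $1\le c<k-1$. A short application of the matrix bound of [6] shows that it is optimal for $c\le k/2$.

**Theorem 3.** Let $1\le c\le k/2$. If $k$-WL distinguishes two $n$-vertex graphs, then $(k+c-1)$-WL distinguishes them within $10c\,n^{k-c}+k$ rounds.

In this range, each additional dimension thus saves a factor $\Theta(n)$ in the worst case.

### Method

Fabian, Morris and Szabó [7], building on [2], make graph bootstrap percolation slow by folding a long chain onto few vertices. In their ladder and dilation chains, many segments share the same vertices, are positioned by linear maps, and are linked end to end. An arithmetic condition makes the folding *proper*: a small configuration that looks like a piece of the chain really is one. We borrow the general idea of a long chain, and our folding resembles theirs.

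Our chain is a ladder with $k$ sides, called rows, and it runs through all values of a counter. Every digit of the counter is encoded by a Reed–Solomon codeword of length $k$, and row $i$ remembers only the $i$-th symbol of each codeword. The carries of the counter link the segments. Properness (Lemma 4) holds because a polynomial of low degree has few roots.

Placing parity equations on a long grid goes back to [4, 8], and reusing their gadgets is the idea of [10]. There the rows are folded periodically, and every factor of a period must be shared by two rows, which halves the exponent. For $c=1$, our only redundancy is one check symbol among $k$.

## 2. Preliminaries

For $\ell\ge2$, the initial $\ell$-WL colour $\chi_0(\bar v)$ of $\bar v\in V(G)^\ell$ is its atomic type. Then
$$\chi_{r+1}(\bar v)=\Big(\chi_r(\bar v),\ \{\!\!\{(\chi_r(\bar v[w/1]),\dots,\chi_r(\bar v[w/\ell])):w\in V(G)\}\!\!\}\Big),$$
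where $\bar v[w/i]$ is $\bar v$ with its $i$-th entry replaced by $w$. The *iteration number* on $G$ is the least $r$ for which $\chi_r$ and $\chi_{r+1}$ induce the same partition. Two graphs are *distinguished after $r$ rounds* if some colour of $\chi_r$ has different multiplicities in them.

Let $\mathsf C^p$ be first-order logic with counting quantifiers and $p$ variables. The *bijective $p$-pebble game* is played with $p$ pairs of pebbles on two possibly coloured graphs $G,H$ of equal order. In each round Spoiler picks up a pair, Duplicator chooses a bijection $g:V(G)\to V(H)$, and Spoiler places the pair on some $v$ and $g(v)$. Duplicator loses when the pebbles fail to define a partial isomorphism.

We use three standard facts; see [4, 11] and [9, Section 2].

* **(F1)** Duplicator can survive $r$ rounds with $p$ pebble pairs if and only if $G$ and $H$ satisfy the same $\mathsf C^p$-sentences of quantifier rank at most $r$.
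* **(F2)** If a $\mathsf C^{\ell+1}$-sentence of rank $r$ separates $G$ and $H$, then $\ell$-WL distinguishes them after $r$ rounds. If $\ell$-WL distinguishes them after $r$ rounds, then a $\mathsf C^{\ell+1}$-sentence of rank at most $r+\ell$ separates them.
* **(F3)** If $\ell$-WL distinguishes $G$ and $H$ and has iteration number $r$ on $G$, then it distinguishes them after $r+1$ rounds.

## 3. The folded chain

Fix $1\le c\le k-1$ and a prime $q\ge k$, and put
$$d=k-c,\qquad p=k+c=2k-d,\qquad L=2k,\qquad B=q^d.$$
Note that $p<L$. The only growing parameter is an integer $m\ge1$.

### The counter

List the polynomials over $\mathbb F_q$ of degree less than $d$ as $f_0,\dots,f_{B-1}$. The points $1,\dots,k$ are distinct in $\mathbb F_q$, so
$$f_a(i)=f_{a'}(i)\text{ for at least $d$ values }i\in[k]\quad\Longrightarrow\quad a=a'.\tag{1}$$
For a string of digits from $\{0,\dots,B-1\}$, define its *$i$-th share*
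$$\lambda_i(a_1,\dots,a_j)=(f_{a_1}(i),\dots,f_{a_j}(i))\in\mathbb F_q^j.$$
By (1), any $d$ shares determine the string. We identify an integer $0\le\nu<B^m$ with its string of $m$ digits in base $B$, least significant first.

An *instruction* is a pair $\theta=(j,a)$ with $1\le j\le m$ and $0\le a\le B-2$. It has two associated strings of length $j$:
$$\theta^-=(B-1,\dots,B-1,a),\qquad \theta^+=(0,\dots,0,a+1).$$
For each $\nu<B^m-1$, exactly one instruction $\theta$ has $\theta^-$ as a prefix of $\nu$. Replacing this prefix by $\theta^+$ gives $\nu+1$, and we say that the increment $\nu\to\nu+1$ *uses* $\theta$. Likewise, if $\theta^+$ is a prefix of $\nu$, then $\nu\ge1$ and $\nu-1\to\nu$ uses $\theta$.

### The control graph and the rows

An *arm* from $u$ to $v$ is a path of length $L$ from $u$ to $v$ whose inner vertices are new. If $u=v$ it is a cycle. All graphs are undirected, but we remember the start and the end of each arm.

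The *control graph* $Q$ has a *hub* $o$, two *terminals* $s^0,s^1$, and the following arms:

* a *terminal arm* from $s^0$ to $o$, and another from $o$ to $s^1$;
* for each instruction $\theta$, an *instruction arm* from $o$ to $o$.

The *rows* $R_1,\dots,R_k$ are disjoint graphs. Row $R_i$ has one *hub vertex* for each word in $\mathbb F_q^m$, two terminals $s_i^0,s_i^1$, and the following arms:

* an arm from $s_i^0$ to $\lambda_i(0)$, and an arm from $\lambda_i(B^m-1)$ to $s_i^1$;
* for each instruction $\theta=(j,a)$ and each $y\in\mathbb F_q^{m-j}$, an arm from $\lambda_i(\theta^-)y$ to $\lambda_i(\theta^+)y$.

Let $\pi:R_1\cup\dots\cup R_k\to Q$ map every arm, from start to end, onto the corresponding arm of $Q$. We say that a vertex or edge lies *over* its image. An arm of $R_i$ over a given arm of $Q$ is determined by its start, and also by its end. Hence distinct edges at a vertex of $R_i$ have distinct images.

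Long carries apply to few words. The number of arms in $R_i$ is therefore only
$$2+(B-1)\sum_{j=1}^m q^{m-j}\le Bq^m.\tag{2}$$

### The chain

Put $T=L(B^m+1)$. Define a walk $\gamma_i(0),\dots,\gamma_i(T)$ in $R_i$ as follows. It goes from $s_i^0$ to $\lambda_i(0)$. For $\nu=0,\dots,B^m-2$ in turn, it goes from $\lambda_i(\nu)$ to $\lambda_i(\nu+1)$ along the arm over the instruction used by this increment. Finally it goes to $s_i^1$.

All $k$ walks project to the same walk $\omega(t)=\pi(\gamma_i(t))$ in $Q$. The walk $\omega$ traverses whole arms from start to end, so it never immediately reverses an edge. We call $t\in\{0,\dots,T\}$ a *time*.

### Properness

A *cluster* is a connected subgraph $C$ of $Q$ with fewer than $L$ edges; a single vertex is allowed. A cluster is a tree and contains at most one of $o,s^0,s^1$. If it contains one of them, that vertex is its *root*. Otherwise we fix any of its vertices as the root.

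A *sheet* of row $i$ over $C$ is a component of the subgraph of $R_i$ formed by the vertices and edges over $C$. A sheet maps injectively into $C$, since $\pi$ is locally injective and $C$ is a tree. From any vertex of a sheet one can follow an arm to a vertex over the root. So every sheet contains exactly one vertex over the root.

A *visit* to $C$ is a maximal interval of times during which $\omega$ uses only vertices and edges of $C$. Every visit traces a path in $C$ through the root, so it has fewer than $L$ steps. During a visit $I$, the walk $\gamma_i$ stays in one sheet, which we denote by $S_i(I)$.

**Lemma 4 (properness).** Let $I$ be a visit to a cluster $C$, and let $J\subseteq[k]$ with $|J|\ge d$.

(a) If $I'$ is a visit to $C$ with $S_i(I')=S_i(I)$ for all $i\in J$, then $I'=I$.

(b) If $v\in V(C)$, and $S_i(I)$ contains a vertex over $v$ for all $i\in J$, then $\omega(t)=v$ for some $t\in I$.

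*Proof.* Suppose first that $o\notin C$. Then $C$ is a subpath of one arm and every visit traverses all of it, which gives (b). A terminal arm is traversed only once, so for (a) we may assume that $I$ occurs during an increment $\nu\to\nu+1$. The sheet $S_i(I)$ determines the arm of $R_i$ containing it, and hence the start $\lambda_i(\nu)$ of that arm. By (1), these shares for $i\in J$ determine $\nu$, and hence $I$.

Now suppose that $o\in C$. The visit passes the hub once, at some counter value $\nu$, and the unique hub vertex of $S_i(I)$ is $\lambda_i(\nu)$. Again (1) gives (a).

For (b) we may assume $v\ne o$. The path in $C$ between $o$ and $v$ is an initial or a final segment of an arm, and for each $i\in J$ it lifts to a path in $S_i(I)$ at $\lambda_i(\nu)$.

If it is an initial segment of the arm of $\theta$, then $\lambda_i(\theta^-)$ is a prefix of $\lambda_i(\nu)$ for all $i\in J$. By (1), $\theta^-$ is a prefix of $\nu$, so $\omega$ leaves the hub along this segment. If it is a final segment of the arm of $\theta$, then in the same way $\theta^+$ is a prefix of $\nu$, so $\omega$ arrives along this segment. If it lies on a terminal arm, then (1) gives $\nu=0$ or $\nu=B^m-1$, as appropriate. In every case $\omega$ traverses the segment during $I$. ∎

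## 4. The graphs

Take a variable $x_u$ for each vertex $u$ of each row, and variables $z_{\tau,1},\dots,z_{\tau,k}$ for each edge $\tau$ of $Q$. For $b\in\{0,1\}$ consider the following equations over $\mathbb F_2$.

* **Edge equations:** $x_u+x_{u'}=z_{\tau,i}$ for each edge $uu'$ of $R_i$ over $\tau$.
* **Rung equations:** $Z_\tau=0$ for each edge $\tau$ of $Q$, where $Z_\tau:=z_{\tau,1}+\dots+z_{\tau,k}$.
* **End equations:** $x_{s_1^1}=b$, and $x_u=0$ for every other terminal $u$ of a row.

Put $\sigma_t=\sum_{i=1}^k x_{\gamma_i(t)}$. The edge and end equations imply
$$\sigma_0=0,\qquad \sigma_T=b,\qquad \sigma_{t-1}+\sigma_t=Z_{\omega(t-1)\omega(t)}.\tag{3}$$

For a row edge $e=uu'$ over $\tau$, let $X_e=\{x_u,x_{u'},z_{\tau,1},\dots,z_{\tau,k}\}$. Let $\mathrm{Sol}_b(e)$ be the set of assignments to $X_e$ that satisfy the edge equation of $e$, the rung equation of $\tau$, and, if $e$ contains a terminal, its end equation. Then $\mathrm{Sol}_0(e)$ is a vector space of size at most $2^k$, and $\mathrm{Sol}_1(e)$ is a coset of it.

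We encode these systems as graphs in a standard way (compare [1, 4]). The coloured graph $G_b$ has a vertex $(e,\beta)$ of colour $e$ for every row edge $e$ and every $\beta\in\mathrm{Sol}_b(e)$. Two vertices $(e,\beta)$ and $(e',\beta')$ are adjacent if $\beta$ and $\beta'$ disagree on a common variable. The graphs $G_0,G_1$ have the same order $n_0$, and by (2),
$$n_0\le\kappa q^m,\qquad\text{where }\kappa=2^kkLB.\tag{4}$$

**Lemma 5.** Spoiler wins the bijective $(k+1)$-pebble game on $G_0,G_1$.

*Proof.* Spoiler pebbles only vertices $(e,0)$ of $G_0$; call this pebbling $e$. These vertices are pairwise non-adjacent. So, until Duplicator loses, the current answers are assignments in the sets $\mathrm{Sol}_1(e)$ that agree on common variables.

Let $e_i(t)=\gamma_i(t-1)\gamma_i(t)$. When $e_1(t),\dots,e_k(t)$ are pebbled, their edge equations and their common rung equation force $\sigma_t=\sigma_{t-1}$. Spoiler begins with $t=1$, where the end equations give $\sigma_0=0$.

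To advance, he treats the rows one at a time. He puts the spare pebble on $e_i(t+1)$ and then frees the pebble on $e_i(t)$. This preserves the value of $x_{\gamma_i(t)}$, and hence that of $\sigma_t$. By induction he forces $\sigma_T=0$, whereas the end equations force $\sigma_T=1$. ∎

## 5. Duplicator's strategy

Call an assignment to all variables *admissible* if it satisfies all edge equations and all end equations for $b=1$. Duplicator will maintain an admissible assignment that also satisfies the pebbled rung equations. We show that Spoiler, away from the two ends, can control $\sigma_t$ on only one short interval of times, and that he can move this interval only slowly.

### Held times

A *position* is a set $P$ of at most $p$ row edges, which we call *pebbles*. Put $X_P=\bigcup_{e\in P}X_e$. The *$P$-clusters* are the components of the graph $(V(Q),\pi(P))$. They are clusters because $p<L$, and the visits to them partition the set of times.

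A $P$-cluster is *terminal* if it contains $s^0$ or $s^1$. It is *full* if every row has a pebble over it. A row is *single* if it contains exactly one pebble of $P$. Since $|P|\le2k-d<2k$,
$$\text{at most one $P$-cluster is full, and if one is, at least $d$ rows are single.}\tag{5}$$

We say that $P$ *holds* a visit $I$ to a $P$-cluster $C$ if either

* $C$ is terminal, or
* $C$ is full, and the pebble of every single row $i$ lies in $S_i(I)$.

We say that $P$ holds a time if it holds the visit containing that time.

**Lemma 6.** (a) A position holds at most one visit to a non-terminal cluster.

(b) If $P\subseteq P'$ are positions and $P$ holds $t$, then $P'$ holds $t$.

*Proof.* Part (a) follows from (5) and Lemma 4(a), with $J$ the set of single rows.

For (b), let $C\subseteq C'$ be the $P$-cluster and the $P'$-cluster containing $\omega(t)$. If $C$ is terminal, so is $C'$. Otherwise $C$ is full, and so is $C'$. A row that is single for $P'$ is then single for $P$, with the same pebble. That pebble lies in the sheet of $\gamma_i(t)$ over $C$, which is contained in its sheet over $C'$. ∎

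### Flips

A *$P$-flip* is an assignment that satisfies all edge equations and all end equations for $b=0$, and vanishes on $X_P$. Adding a $P$-flip preserves admissibility and all values on $X_P$. In particular it preserves $Z_\tau$ for every $\tau\in\pi(P)$.

**Lemma 7.** Let $P$ be a position.

(a) Let $C$ be a $P$-cluster that is neither terminal nor full. There is a $P$-flip that changes $\sigma_t$ exactly when $\omega(t)\in C$, and changes $Z_\tau$ exactly when $\tau$ has precisely one endpoint in $C$.

(b) If $P$ does not hold $t$, then some $P$-flip changes $\sigma_t$.

*Proof.* (a) Choose a row $i$ with no pebble over $C$. Set $x_u=1$ for the vertices $u$ of $R_i$ over $C$. Set $z_{\tau,i}=1$ for the edges $\tau$ with precisely one endpoint in $C$, and set all other variables to $0$. The edge equations hold, and the end equations hold because $C$ is not terminal. No such edge $\tau$ lies in $\pi(P)$, and no such vertex $u$ belongs to a pebble. So this is the required $P$-flip.

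(b) Let $C$ be the $P$-cluster containing $\omega(t)$. It is not terminal, and by (a) we may assume that it is full. Then some single row $i$ has its pebble $e$ in a sheet over $C$ different from that of $\gamma_i(t)$. As there are two such sheets, $C$ does not lie in the interior of a terminal arm. Thus $C$ contains $o$ or lies in the interior of an instruction arm.

Since $|P|<L$, we can choose on every arm of $Q$ an edge outside $\pi(P)$, called the *gap* of that arm. Let $A$ be the component of $o$ after deleting all gaps. It contains every vertex of every instruction arm, and it contains $C$.

For a vertex $u$ of $R_i$ over $A$, let $h(u)\in\mathbb F_q^m$ be the hub vertex reached by following its arm without crossing an edge over a gap. For a hub vertex put $h(u)=u$. The function $h$ is constant on each sheet over $C$. It takes different values on different sheets, because a vertex $u$ over the root of $C$ is determined by $h(u)$. Hence there is a coordinate $j$ in which $h(\gamma_i(t))$ differs from the value of $h$ on $e$.

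Set $x_u=1$ if $u$ is a vertex of $R_i$ over $A$ with $h(u)_j=h(\gamma_i(t))_j$. Set all other $x$-variables to $0$. We claim that, for an edge $uu'$ of $R_i$, the sum $x_u+x_{u'}$ depends only on $\tau=\pi(uu')$.

* If $\tau$ is not a gap, the sum is $0$.
* If $\tau$ is the gap of a terminal arm, only one edge of $R_i$ lies over it.
* If $\tau$ is the gap of the arm of $\theta=(j',a)$, then $h(u)$ and $h(u')$ are $\lambda_i(\theta^-)y$ and $\lambda_i(\theta^+)y$ for some $y$. For $j>j'$ their $j$-th letters agree, so the sum is $0$. For $j\le j'$ their $j$-th letters do not depend on $y$.

Give $z_{\tau,i}$ this common value, and set the remaining $z$-variables to $0$. All edge equations now hold. The end equations hold since $A$ contains no terminal.

The $z$-variables vanish except at gaps. The $x$-variables vanish outside row $i$ and at both ends of $e$, the only pebble in that row. So we have a $P$-flip. It has $x_{\gamma_i(t)}=1$, and therefore changes $\sigma_t$. ∎

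### The invariant

Let $0\le\rho\le T/2$. A time $t$ is *$\rho$-safe* under an admissible assignment if
$$t<\rho\ \Rightarrow\ \sigma_t=0\qquad\text{and}\qquad t>T-\rho\ \Rightarrow\ \sigma_t=1.$$
At most one of the two hypotheses applies, so at least one value of $\sigma_t$ makes $t$ safe.

A pair $(P,\alpha)$ is *$\rho$-good* if $\alpha$ is admissible, $Z_\tau=0$ under $\alpha$ for all $\tau\in\pi(P)$, and every time held by $P$ is $\rho$-safe. By Lemma 6(b), removing pebbles preserves this property.

**Lemma 8 (extension).** Let $L\le\rho\le T/2$, and let $(P,\alpha)$ be $\rho$-good with $|P|<p$. Let $e$ be any row edge and put $P'=P\cup\{e\}$. Then there is an assignment $\alpha'$ that agrees with $\alpha$ on $X_P$ and for which $(P',\alpha')$ is $(\rho-L)$-good.

*Proof.* Let $\tau=\pi(e)$. If $P'$ holds a visit to a non-terminal cluster, call it $I$; it is unique by Lemma 6(a). It suffices to add $P$-flips to $\alpha$ so that

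1. $Z_\tau=0$, and
2. if $I$ exists, some time in $I$ is $\rho$-safe.

Indeed, all rung equations of $\pi(P')$ then hold, so by (3), $\sigma_t$ is constant on each visit to a $P'$-cluster. As $I$ has fewer than $L$ steps, all its times are $(\rho-L)$-safe. The only visit to the cluster of $s^0$ contains time $0$. Its times satisfy $t<L\le T/2$ and $\sigma_t=0$, so they are safe. The cluster of $s^1$ is symmetric.

Starting from $\alpha$, we can make any one chosen time $t$ $\rho$-safe with at most one $P$-flip. If $P$ holds $t$, it is safe already, and otherwise Lemma 7(b) applies. Call this *securing* $t$. Below we secure at most one time, and always do so before adding any other flip.

If $\tau\in\pi(P)$, then condition 1 holds and is preserved by $P$-flips. We secure any time in $I$, if $I$ exists, and are done.

Otherwise $\tau$ joins two distinct $P$-clusters $C_1,C_2$ into one $P'$-cluster $C$. Name them so that the root of $C$ lies in $C_1$. Then $C_2$ is not terminal. Let $v$ be the endpoint of $\tau$ in $C_2$.

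*Case 1: $C_2$ is not full.* If $I$ exists, secure the time $t\in I$ at which $\omega$ passes the root of the visited cluster. Note that $\omega(t)\notin C_2$. If now $Z_\tau=1$, add the flip of Lemma 7(a) for $C_2$. This corrects $Z_\tau$ without changing $\sigma_t$.

*Case 2: $C_2$ is full and $C_1$ is not terminal.* By (5), $C_1$ is not full, and $C$ is the only full $P'$-cluster.

Suppose that $I$ exists, so that it is a visit to $C$. At least $d$ rows are single for $P'$. In each such row $i$, the pebble lies in $S_i(I)$, and it lies over $C_2$ because $C_2$ is full. The sheet $S_i(I)$ is connected and also contains a vertex over the root of $C$, which is in $C_1$. It therefore contains a vertex over $v$. By Lemma 4(b), there is $t\in I$ with $\omega(t)=v$. Secure this time.

Whether or not $I$ exists, if now $Z_\tau=1$, add the flip of Lemma 7(a) for $C_1$. This corrects $Z_\tau$ and does not affect the secured time, since $v\notin C_1$.

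*Case 3: $C_2$ is full and $C_1$ is terminal.* The only full $P'$-cluster is terminal, so $I$ does not exist. Suppose that $s^0\in C_1$. The walk $\omega$ begins by running through $C_1$ and then $\tau$, reaching $v$ at a time $t<L\le\rho$. Secure $t$, so that $\sigma_t=0$. The first $t-1$ edges of $\omega$ lie in $\pi(P)$, so $\sigma_{t-1}=\sigma_0=0$. By (3), $Z_\tau=0$. The case $s^1\in C_1$ is symmetric, with both parities equal to $1$. ∎

**Proposition 9.** Duplicator can survive at least $B^m/2$ rounds of the bijective $p$-pebble game on $G_0,G_1$.

*Proof.* Let $P$ be the set of colours of the pebbled vertices. After $r$ rounds, Duplicator maintains an assignment $\alpha$ such that $(P,\alpha)$ is $(T/2-rL)$-good and each placed pebble pair has the form
$$(e,\beta)\in V(G_0),\qquad (e,\beta+\alpha|_{X_e})\in V(G_1).$$
Such pairs define a partial isomorphism, since adding one global assignment preserves agreement and disagreement on every variable.

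Initially $P=\varnothing$, which holds only the times $0$ and $T$, so any admissible assignment will do. For example, set $x_{s_1^1}=1$, set $z_{\tau,1}=1$ for the edge $\tau$ at $s^1$, and set everything else to $0$.

After Spoiler picks up a pair, the remaining position $P$ is still good and has $|P|<p$. For each row edge $e$, let $\alpha^e$ be the assignment given by Lemma 8. Then $\alpha^e|_{X_e}\in\mathrm{Sol}_1(e)$, so
$$(e,\beta)\longmapsto(e,\beta+\alpha^e|_{X_e})$$
is a bijection $V(G_0)\to V(G_1)$. Duplicator plays it. If Spoiler chooses a vertex of colour $e$, she replaces $\alpha$ by $\alpha^e$. As these agree on $X_P$, the invariant is maintained.

Lemma 8 applies in round $r$ provided $T/2-(r-1)L\ge L$. She therefore survives $\lfloor T/(2L)\rfloor=\lfloor(B^m+1)/2\rfloor\ge B^m/2$ rounds. ∎

## 6. Proofs of Theorem 1 and Corollary 2

Given a large $n$, choose $m$ maximal with $2\kappa q^m+5\le n$. Then $n\ge2n_0+5$ by (4). Also $q^m=\Omega(n)$, so
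$$B^m=(q^m)^d=\Omega(n^{k-c}).$$

It remains to remove the colours and pad to $n$ vertices. List the colours as $e_1,\dots,e_N$, where $N\le n_0$. Form $H_b$ from $G_b$ as follows. Add a path $w_0w_1\dots w_N$, and for $j\ge1$ join $w_j$ to all vertices of colour $e_j$. Add an apex adjacent to the whole path and to $n-n_0-N-2$ new leaves. Then forget the colours. The graph $H_b$ is simple and has $n$ vertices.

The apex has degree $n-n_0-1\ge n_0+4$, while every other vertex has degree at most $n_0+3$. The original vertices are those outside the closed neighbourhood of the apex. The path consists of the neighbours of the apex of degree at least $2$, and $w_0$ is the only one of degree exactly $2$. The vertex $w_j$ is at distance $j$ from $w_0$ within the path.

Hence every original colour class is defined by a $\mathsf C^3$-formula, the same in $H_0$ and $H_1$. By Lemma 5 and (F1), a $\mathsf C^{k+1}$-sentence separates $G_0$ and $G_1$. Relativise it to the original vertices and substitute these definitions for the colours. The resulting sentence separates $H_0$ and $H_1$, so $k$-WL distinguishes them by (F2).

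Duplicator's bijections in Proposition 9 preserve colours. Extended by the identity on the new vertices, they let her survive equally long on $H_0,H_1$. By (F1) and (F2), $(p-1)$-WL needs at least $B^m/2-p=\Omega(n^{k-c})$ rounds to distinguish these graphs. Since $p-1=k+c-1$, this proves Theorem 1.

For $c=1$, (F3) shows that the iteration number of $k$-WL on $H_0$ is $\Omega(n^{k-1})$. Döring and Neuen [6] prove $\mathrm{WL}_2(n)\le5(n-1)$ and $\mathrm{WL}_k(n)=O(n^{k-1}/(k-2)!+n^{k-2})$ for $k\ge3$. Corollary 2 follows. ∎

## 7. Proof of Theorem 3

We follow the matrix approach of [9, 13], with blocks of $c$ coordinates in place of single coordinates. We need the following bound of Döring and Neuen on what they call $\mathsf M_D(\mathbb C)$-sequences (see [6, Section 2.1]).

> Let $\mathcal A_0\subsetneq\mathcal A_1\subsetneq\dots\subsetneq\mathcal A_r$ be linear spaces of complex $D\times D$ matrices, each closed under conjugate transposition. Suppose that $\mathcal A_0$ contains the identity, and that $XY\in\mathcal A_{j+1}$ whenever $j<r$ and $X,Y\in\mathcal A_j$. Then $r\le5(D-1)$.

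Let $G,H$ be $n$-vertex graphs distinguished by $k$-WL. Partition $V(G)^k\sqcup V(H)^k$ according to which $\mathsf C^{k+c}$-formulas of quantifier rank at most $cj$ a tuple satisfies, and call this partition $\mathcal P_j$. Within this finite set, each class is defined by one such formula.

Write a $k$-tuple as $(\bar u,\bar v,\bar w)$ with $|\bar u|=k-2c$ and $|\bar v|=|\bar w|=c$. Index matrices by $V(G)^{k-c}\sqcup V(H)^{k-c}$, so that $D=2n^{k-c}$. For $K\in\mathcal P_j$, let $M_K$ have entry $1$ at $((\bar u,\bar v),(\bar u,\bar w))$ for each $(\bar u,\bar v,\bar w)\in K$, and entry $0$ elsewhere. Let $\mathcal A_j$ be the span of these matrices.

The spaces $\mathcal A_j$ are nested, and $\dim\mathcal A_j=|\mathcal P_j|$. They contain the identity, because $\bar v=\bar w$ is a quantifier-free condition. They are closed under conjugate transposition, because exchanging $\bar v$ and $\bar w$ permutes the classes.

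For $K,K'\in\mathcal P_j$, the entry of $M_KM_{K'}$ at $((\bar u,\bar v),(\bar u,\bar w))$ is the number of $c$-tuples $\bar y$ with
$$(\bar u,\bar v,\bar y)\in K\quad\text{and}\quad(\bar u,\bar y,\bar w)\in K',$$
and all other entries are $0$. After permuting variables, both conditions are $\mathsf C^{k+c}$-formulas of rank at most $cj$. The number of such $\bar y$ can be specified with $c$ further nested levels of counting quantifiers. It is therefore constant on each class of $\mathcal P_{j+1}$, so $M_KM_{K'}\in\mathcal A_{j+1}$.

By the quoted bound, $\mathcal P_j=\mathcal P_{j+1}$ for some $j\le5(D-1)<10n^{k-c}$. One $k$-WL step can be expressed with one further level of counting quantifiers, so $\mathcal P_j$ is stable under that step. It also refines atomic types. By induction it refines every $k$-WL colouring of the two graphs.

Since $k$-WL distinguishes $G$ and $H$, some class of $\mathcal P_j$ contains different numbers of tuples from $G$ and from $H$. Counting these tuples gives a separating $\mathsf C^{k+c}$-sentence of rank at most $cj+k\le10c\,n^{k-c}+k$. Theorem 3 follows from (F2). ∎

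**Remark.** We have not optimised the dependence on $k$: with $q\le2k$, the constant in Theorem 1 is $k^{-O(k^2)}$. For $k/2<c\le k-1$, we do not know whether the exponent $k-c$ is optimal.
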